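# The complex Brennan conjecture and the asymmetry of the universal integral means spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B_b(t)$, $t\in\mathbb C$, be the universal integral means spectrum of bounded univalent functions. We prove that $B_b(t)=|t|-1$ for all complex $t$ with $|t|\ge2$, and that $B_b(t)<|t|^2/4$ for $0<|t|<2$. This proves the complex (circular) Brennan conjecture and its sharp analogue for quasidisks. We also show that $B_b$ has a phase transition of infinite order at $t=-2$. It follows that the spectrum is not an even function.

## 1. Introduction

For $f$ univalent in the unit disk $\mathbb D$ and $t\in\mathbb C$, put $|(f')^t|=\exp\operatorname{Re}(t\log f')$ and

$$\beta_f(t)=\limsup_{r\to1}\frac{\log\int_{|\zeta|=r}|(f')^t|\,|d\zeta|}{\log\frac1{1-r}},\qquad B_b(t)=\sup\{\beta_f(t): f\text{ bounded and univalent}\}.$$

Real exponents measure stretching, and imaginary exponents measure rotation.

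Baranov and Fedorovskiy [BF] showed that the growth exponent $\gamma_0$ of the boundary length for bounded univalent rational functions satisfies $B_b(1)\le\gamma_0\le1/2$. Belov, Borichev and Fedorovskiy [BBF] later proved that $\gamma_0=1/2$. This paper concerns the other unknown in that inequality, the spectrum $B_b$.

Kraetzer [Kr] for real $t$, and Binder [Bi] for complex $t$, conjectured that $B_b(t)=|t|^2/4$ for $|t|\le2$ and $B_b(t)=|t|-1$ for $|t|\ge2$. The best previous results are the following.

* **Real exponents.** OpenAI proved Brennan's conjecture $B_b(-2)=1$ in [O1], and the bound $B_b(-1)<1/4$ in [O2]. Binder, Ivrii, Prause and Smirnov [BIPS] proved $B_b(t)\le t^2/4$ on $[-2,2]$. They also state the strict inequality for $0<|t|<2$, deferring the details. Hedenmalm [He] proved the corresponding strict bound for the asymptotic variance.
* **Near $t=\pm2$.** Jones and Makarov [JM] showed that $B_b(2-\varepsilon)-(1-\varepsilon)$ is of order $\varepsilon^2$. Carleson and Makarov [CM] showed that $B_b(-2+\varepsilon)-(1-\varepsilon)$ is positive, and by [BIPS] it is at most $\varepsilon^2/4$.
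* **Complex exponents.** There are non-sharp bounds of Hedenmalm and Shimorin [HS], and of Baranov and Hedenmalm [BH] near $t=2$.

These results leave two parts of the conjectural picture undecided. One is the *circular Brennan conjecture*, that $B_b=1$ on the whole circle $|t|=2$; see [BP], [Bi] and [Pr, Conjecture 1.1]. The other is the symmetry: is $B_b(t)=B_b(|t|)$, or at least $B_b(-t)=B_b(t)$? We settle both.

**Theorem A.** *For all complex $t$,*

$$B_b(t)=|t|-1\quad\text{if }|t|\ge2,\qquad B_b(t)<|t|^2/4\quad\text{if }0<|t|<2 .$$

Thus $\int_{\mathbb D}|(f')^t|\,dA<\infty$ for every bounded univalent $f$ and every $|t|<2$, and the radius $2$ is sharp in every direction. For example, $\exp(s|\arg f'|)$ is area integrable for every $s<2$.

For $0<k<1$, let $B_k(t)$ be the supremum of $\beta_f(t)$ over the univalent $f$ that extend to quasiconformal maps of $\mathbb C$ with Beltrami coefficient bounded by $k$.

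**Corollary B.** *$B_k(t)=k|t|-1$ if $|t|\ge2/k$, and $B_k(t)<k^2|t|^2/4$ if $0<|t|<2/k$.*

Previously, Prause and Smirnov [PS] had the bound $k^2t^2/4$ in a range of positive $t$, and Prause [Pr] had the equality in a sector around the positive axis. Ivrii [Iv] had the strict inequality for small $k$ and $k|t|$.

**Theorem C.** *There are absolute constants $c_0,C_0>0$ such that for all small $\varepsilon>0$*

$$e^{-C_0/\varepsilon}\le B_b(-2+\varepsilon)-(1-\varepsilon)\le e^{-c_0/\varepsilon}.$$

*Consequently $B_b(-t)<B_b(t)$ for all real $t<2$ close enough to $2$.*

So the spectrum is rotation invariant for $|t|\ge2$, but it fails to be even in $|t|<2$. Its exact values for $0<|t|<2$ remain unknown.

**Method.** We use the signed-area method introduced in [O1, O2] and simplified in [BIPS]. For real $t$, that method compares the maxima and saddles of $\log y-c\log|F-\xi|$, where $F$ is univalent in a half-plane. For complex $t$ the potential becomes $\log y-\operatorname{Re}(c\log(F-\xi))$, which is multivalued. Its level curves spiral, and the weight of a critical point depends on the branch, so the ordinary index count does not give the required comparison. The main new step, in Section 3, counts the critical points on one distinguished branch by refining Hopf's secant argument [Ho]. Theorem C comes from classifying the maps for which this count loses nothing at $t=-2$.

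## 2. Preliminaries

Write $z=x+iy$ and $\mathbb H=\{y>0\}$. For $H$ univalent in $\mathbb H$ put $N_H=H''/H'$. We freely use Koebe's theorems and the compactness of the family normalized by $H(i)=0$, $H'(i)=1$. The inequality $|a_2|\le2$ reads

$$|1+iyN_H|\le2. \tag{2.1}$$

Let $\mathcal S$ be the usual normalized class in $\mathbb D$. The *lift* of $f\in\mathcal S$ is

$$F(z)=z-i\log\big(f(\zeta)/\zeta\big),\qquad \zeta=e^{iz}.$$

It is univalent in $\mathbb H$, satisfies $F(z+2\pi)=F(z)+2\pi$, and has $F'=\zeta f'/f$. We call $f$ *smooth* if it is univalent near $\overline{\mathbb D}$. In that case $F$ is univalent near $\overline{\mathbb H}$, and $F-z$ and $\log F'$ are bounded.

Grunsky's inequality [Du, Ch. 4] states that

$$\Big|\log\frac{\zeta f'(\zeta)}{f(\zeta)}\Big|\le\log\frac{1+|\zeta|}{1-|\zeta|},\qquad f\in\mathcal S. \tag{2.2}$$

Define the uniform spectrum

$$B^*(t)=\limsup_{r\to1}\frac{\log\sup_{f\in\mathcal S}\int_{|\zeta|=r}|(\zeta f'/f)^t|\,|d\zeta|}{\log\frac1{1-r}}.$$

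By (2.2), the quotients here are uniformly Lipschitz in $t$ for $r\ge1/2$, and $B^*$ is $1$-Lipschitz. If $f\in\mathcal S$ is bounded, then $\log(f/\zeta)$ has finite Dirichlet integral, so it is $O\big(\sqrt{\log(1/(1-|\zeta|))}\big)$. Hence

$$B_b\le B^*.$$

All our upper bounds for $B_b$ will be proved for $B^*$.

## 3. Counting critical points on one branch

Let $F$ be the lift of a smooth $f\in\mathcal S$, and let $c\in\mathbb C\setminus\{0\}$. Define on $\mathbb H$

$$G=F-icyF',\qquad v=(1-\operatorname{Re}c)\log y-\operatorname{Re}(c\log F'),$$

$$J=|d-iyN_F|^2-\tfrac14,\qquad\text{where } d=\tfrac1c-\tfrac12 .$$

Since $G_z=cF'(d-iyN_F)$ and $G_{\bar z}=cF'/2$, we have

$$\det DG=|c|^2|F'|^2J. \tag{3.1}$$

**Proposition 3.1.** *For each $\eta>0$ there is $\kappa_0=\kappa_0(\eta)>0$ with the following property. Let $\operatorname{Re}c>1$ and $\operatorname{Im}c>0$, and let $\xi\notin F(\mathbb R)$ be a regular value of $G$. Then for all but countably many $\lambda\in\mathbb R$,*

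$$\sum_{G(z)=\xi,\ v(z)>\lambda}\operatorname{sgn}J(z)\le-\#\{z: G(z)=\xi,\ J(z)<-\eta,\ \lambda<v(z)<\lambda+\kappa_0\}. \tag{3.2}$$

**Proof.** *Step 1: the covering surface.* Put

$$\Sigma=\{w\in\mathbb C:\ \xi+ice^{w/c}\in F(\mathbb H)\},\qquad z(w)=F^{-1}(\xi+ice^{w/c}).$$

Write $z_*=F^{-1}(\xi)$ if $\xi\in F(\mathbb H)$. Then $z:\Sigma\to\mathbb H\setminus F^{-1}(\xi)$ is a covering whose fibres are cosets of $2\pi ic\,\mathbb Z$. On $\Sigma$, with $y=\operatorname{Im}z(w)$, define

$$P=\log y-\operatorname{Re}w,\qquad \ell=\log y+\log F'(z)-w/c,\qquad \rho=e^{\ell}.$$

Direct calculation, with the gradient written as a complex number, gives

$$\frac{dz}{dw}=\frac{iy}\rho,\qquad \nabla P=\frac1{\bar\rho}-1,\qquad \Delta P=-|\rho|^{-2}<0,$$

$$G(z)-\xi=ice^{w/c}(1-e^\ell),\qquad P=v(z)+\operatorname{Re}(c\ell).$$

So the critical points of $P$ are the lifts of the points of $G^{-1}(\xi)$, and there are countably many. Each point of $G^{-1}(\xi)$ has exactly one lift with $\ell=0$. At that lift $P=v$ and $\operatorname{sgn}\det D\ell=\operatorname{sgn}J$. The left side of (3.2) is therefore the signed number of zeros of $\ell$ in $U=\{P>\lambda\}$.

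Let $\lambda$ be a regular value of $P$. Orient $\Gamma=\{P=\lambda\}$ with $U$ on the left, and let $s$ be arclength. With $\propto$ denoting equality up to a positive factor,

$$\frac{dw}{ds}\propto i(|\rho|^2-\rho),\qquad \frac{dz}{ds}\propto1-\bar\rho. \tag{3.3}$$

The map $z$ is injective on $\Gamma$, because translation by $2\pi ic$ changes $P$ by $2\pi\operatorname{Im}c\ne0$.

*Step 2: reduction to indices.* Put $\theta=\operatorname{Im}(w/c)$. Then $\operatorname{Im}\ell=-\theta+O(1)$, and

$$P=P_0(z)+\theta\operatorname{Im}c,\qquad P_0(z)=\log y-\operatorname{Re}c\,\log|(F(z)-\xi)/c|.$$

As $z\to\mathbb R\cup\{\infty\}$ we have $P_0\to-\infty$, since $\operatorname{Re}c>1$ and $\xi\notin F(\mathbb R)$. As $z\to z_*$, both $P_0$ and $\operatorname{Re}\ell$ tend to $+\infty$. It follows that $\theta$ is a proper function on $\Gamma$, and that the set

$$E=\{w\in\Sigma: P\ge\lambda,\ \ell\in(-\infty,0]\}$$

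is compact.

Let $X=\mathbb C\setminus(-\infty,0]$. The *index* of a closed path in $\mathbb C\setminus\{0\}$ is its winding number about $0$. For a path whose two ends lie in $X$, define the index by closing it up inside $X$. Then

$$\text{the left side of (3.2)}=\sum_\gamma\operatorname{ind}(\ell|_\gamma), \tag{3.4}$$

where $\gamma$ runs over the components of $\Gamma$.

To see this, take $\chi\in C_c^\infty(\Sigma)$ with $0\le\chi\le1$ and $\chi=1$ near $E$. Since $X$ is starlike about $1$, the function $\tilde\ell=\chi\ell+1-\chi$ has the same zeros in $U$ and the same indices as $\ell$. It equals $1$ off a compact set, so Stokes' theorem for $d\arg\tilde\ell$ gives (3.4).

We now show that every term in (3.4) is $0$ or $-1$.

*Step 3: extension to chords.* Let $w(s)$, $a\le s\le b$, be an arc of a non-closed component or one full circuit of a closed component. Write $z(s)=z(w(s))$. On the triangle $a\le s\le s'\le b$ define

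$$T=\frac{w(s')-w(s)}{|w(s')-w(s)|},\qquad Q=i\,\frac{w(s')-w(s)}{z(s')-z(s)} .$$

Both extend continuously and without zeros to the whole triangle, because $w$ and $z$ are injective on $\Gamma$. On the diagonal, $T=dw/ds$ and $Q=\rho/y$. At the corner $(a,b)$ of a closed circuit, $T=-dw/ds$ and $Q=\rho/y$.

Let $\alpha$ be the continuous argument of $Q$ that equals $\operatorname{Im}\ell$ on the diagonal. Put

$$\Theta=\operatorname{Im}T+i(\alpha+\pi\operatorname{Re}T).$$

We claim that $\Theta$ *does not vanish.* At a zero we would have $T=\pm1$ and $Q<0$. For a genuine chord, this makes $\operatorname{Re}(w(s')-w(s))$ and $y(s')-y(s)$ nonzero and of opposite signs. That is impossible, since $\log y=\lambda+\operatorname{Re}w$ on $\Gamma$. For a degenerate chord, $Q<0$ means $\rho<0$, and then $T=\pm i$ by (3.3). This proves the claim.

On the diagonal, (3.3) shows that $\operatorname{Re}T$ has the sign of $\sin\alpha$. Hence $\operatorname{Im}\Theta$ has the sign of $\alpha=\operatorname{Im}\ell$. If $\alpha=0$, then $\Theta=\operatorname{sgn}(\rho-1)=\operatorname{sgn}\ell$. So the linear homotopy from $\ell(w(s))$ to $\Theta(s,s)$ avoids $0$, and it stays in $X$ wherever $\ell\in X$.

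The triangle is simply connected. We may therefore compute indices from $\Theta$ along its *two sides* $(a,a)\to(a,b)\to(b,b)$.

*Step 4: a closed component has index $0$ or $-1$.* Let $\gamma$ be closed. Then $z(\gamma)$ is a Jordan curve along which $F-\xi=ice^{w/c}$ has winding number zero. So it does not enclose $z_*$, and its interior lifts conformally to the interior of $\gamma$. There $P>\lambda$ by superharmonicity. Thus both $\gamma$ and $z(\gamma)$ are positively oriented.

Start the circuit at a point where $\operatorname{Re}w$, equivalently $y$, is maximal. On the first side, the two vectors $w(s')-w(a)$ and $-i(z(s')-z(a))$ stay in the closed left half-plane. Both start in direction $i$ and end in direction $-i$. On the second side, the corresponding vectors stay in the closed right half-plane and return to direction $i$. Their quotient is $Q$. Hence $T$ makes one positive turn, and there is an integer $m$ such that

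$$|\alpha-2\pi m|\le\pi\quad\text{on both sides.}$$

If $m\ne0$, then $\operatorname{Im}\Theta$ does not change sign, and the index is $0$.

If $m=0$, then $\Theta$ is never a negative multiple of $i\bar T=\operatorname{Im}T+i\operatorname{Re}T$, since that would force $T=\pm1$ and $|\alpha|>\pi$. The index is then that of $i\bar T$, namely $-1$.

*Step 5: a non-closed component has index $0$.* Let $\gamma$ be non-closed. By properness, $\theta$ tends to $+\infty$ or $-\infty$ at each end.

The point $z_*$ must exist. Otherwise $(F-\xi)/(z+i)$ would be continuous and zero-free on $\overline{\mathbb H}\cup\{\infty\}$, and $\theta$ would be bounded on $\gamma$. The same reasoning applied to $(F-\xi)/(z-z_*)$ shows that $\theta=\arg(z-z_*)+O(1)$ along $\gamma$. Note also that

$$\operatorname{Im}w=\theta\operatorname{Re}c+\operatorname{Im}c\,\log|(F-\xi)/c|.$$

At an end where $\theta\to-\infty$, we have $P_0\to+\infty$. So $z\to z_*$, $\operatorname{Im}w\to-\infty$ and $\rho\to\infty$. By (3.3), $dw/ds\to i$. Hence this end is $s\to-\infty$.

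At an end where $\theta\to+\infty$, we have $P_0\to-\infty$. So $z$ leaves every compact subset of $\mathbb H$, and $\operatorname{Im}w\to+\infty$. Consider the vertical segment from $z_*$ down to $\mathbb R$. Near its foot, $|\rho|=|cyF'/(F-\xi)|<1$. By (3.3), the far part of this end crosses the segment only from left to right, that is, counterclockwise about $z_*$. Since $\arg(z-z_*)\to+\infty$, this end is $s\to+\infty$.

Therefore $\operatorname{Im}w(s)\to\pm\infty$ as $s\to\pm\infty$. For large $L$, let $a$ be the last time at which $\operatorname{Im}w=-L$, and let $b$ be the first later time at which $\operatorname{Im}w=L$. Then $\ell\in X$ outside $(a,b)$. On the two sides of the triangle $\operatorname{Re}\Theta=\operatorname{Im}T\ge0$, so $\Theta\in X$ there. The index is $0$.

*Step 6: the gain from a definite maximum.* This step parallels the gain at saddles used in [He]. Suppose $G(z_0)=\xi$ and $J(z_0)<-\eta$, and let $w_0$ be the lift of $z_0$ with $\ell=0$. Near $w_0$ use the coordinate $u=(z-z_0)/y_0$, and put

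$$g(u)=\frac{F(z_0+y_0u)-F(z_0)}{y_0F'(z_0)}\in\mathcal S .$$

Then

$$\begin{aligned}P-v(z_0)&=\log(1+\operatorname{Im}u)-\operatorname{Re}\Big[c\log\Big(1+\frac{g(u)}{ic}\Big)\Big]\\&=-\tfrac14|u|^2-\tfrac12\operatorname{Re}\big[(d-iy_0N_F(z_0))u^2\big]+O(|u|^3).\end{aligned}$$

The third derivatives are bounded by an absolute constant on a fixed disk about $0$, because $g\in\mathcal S$ and $|c|>1$. So there are $r_0,\kappa_0>0$, depending only on $\eta$, such that $P$ is strictly concave on $|u|\le r_0$ and $P\le v(z_0)-\kappa_0$ on $|u|=r_0$.

If $\lambda<v(z_0)<\lambda+\kappa_0$, then $\Gamma$ has a closed component that encloses $w_0$ and no other zero of $\ell$. Its index is $\operatorname{sgn}J(z_0)=-1$. Distinct points $z_0$ give distinct components. All other terms of (3.4) are nonpositive, and (3.2) follows. ∎

## 4. An integral inequality

Let $\mathcal P=\{(t,\beta):t\in\mathbb C\setminus\{0\},\ 0<\beta\le1,\ \beta+1>\operatorname{Re}t\}$. For $(t,\beta)\in\mathcal P$ choose

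$$p=\beta+1-\operatorname{Re}t,\qquad c=\frac{2-t}{p}.$$

This fixes $d$ and $J$. Put $R=[0,2\pi]\times(0,1]$ and

$$W=y^{\beta-1}|(F')^t|,\qquad K=\Big|d+\frac\beta t\Big|^2+\frac\beta{|t|^2}-\frac14 .$$

Unmarked integrals are with respect to area.

**Proposition 4.1.** *For every $\eta>0$ and every smooth $f\in\mathcal S$,*

$$\int_RWJ=K\int_RW+O(1), \tag{4.1}$$

$$K\int_RW+\kappa\int_{R\cap\{J<-\eta\}}W\le C+C\int_R\min(W,|F'|^2). \tag{4.2}$$

*The constants $\kappa,C>0$ depend on $\eta$. All constants are independent of $f$ and locally uniform on $\mathcal P$.*

**Proof.** Let $u=|(F')^t|$ and $M(y)=\int_0^{2\pi}u\,dx$. We have $u_z=\frac t2N_Fu$ and $\Delta u=|t|^2|N_F|^2u$. By periodicity,

$$\int_0^{2\pi}N_Fu\,dx=-\frac{iM'}t,\qquad \int_0^{2\pi}|N_F|^2u\,dx=\frac{M''}{|t|^2}.$$

Hence

$$\int_0^{2\pi}uJ\,dx=\big(|d|^2-\tfrac14\big)M-2\operatorname{Re}(\bar d/t)\,yM'+|t|^{-2}y^2M''.$$

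Multiply by $y^{\beta-1}$ and integrate by parts over $(0,1)$. The boundary terms vanish at $0$ and are uniformly bounded at $1$. The coefficient of $\int_0^1y^{\beta-1}M\,dy$ is

$$|d|^2-\tfrac14+2\beta\operatorname{Re}(\bar d/t)+\beta(\beta+1)|t|^{-2}=K.$$

This proves (4.1).

For (4.2), assume first that $\beta<1$ and $\operatorname{Im}t<0$. Then $\operatorname{Re}c>1$ and $\operatorname{Im}c>0$. Put $V=e^{pv}=W/|F'|^2$ and $q=e^{-p\kappa_0}$.

Integrate (3.2) against $pe^{p\lambda}d\lambda$ over $\lambda>0$, and then over $\xi\in\mathbb C/2\pi\mathbb Z$. Almost every $\xi$ is allowed, by Sard's theorem. The area formula and (3.1) give

$$\int_{\mathbb H/2\pi\mathbb Z}\Big[(V-1)_+J+\big((V-1)_+-(qV-1)_+\big)|J|\,\mathbf 1_{\{J<-\eta\}}\Big]|F'|^2\le0 .$$

The function $J$ is uniformly bounded by (2.1). On $R$ the integral converges absolutely, since $\beta>0$ and $f$ is smooth. For $y\ge1$, (2.2) gives $(V-1)_+\le Ce^{-y}$, so that region contributes $O(1)$. On $R$ use

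$$(V-1)_+=V-\min(V,1),\qquad (qV-1)_+\le qV .$$

Together with (4.1), this gives (4.2) with $\kappa=(1-q)\eta$.

The case $\operatorname{Im}t>0$ follows on replacing $f(\zeta)$ by $\overline{f(\bar\zeta)}$. The constants stay controlled as $\operatorname{Im}t\to0$ or $\beta\to1$. So the remaining cases follow, for each fixed smooth $f$, by dominated convergence and Fatou's lemma. ∎

Note that $K>0$ whenever $\beta>|t|^2/4$. This alone leads to the non-strict bound $B^*(t)\le|t|^2/4$. The second term of (4.2) is needed only for strictness and for Theorem C.

## 5. Proofs of Theorem A and Corollary B

**Upper bounds in Theorem A.** Fix $0<|t|<2$ and put $\beta_0=|t|^2/4$. At $\beta=\beta_0$ we have

$$p=|2-t|^2/4,\qquad d=-\bar t/4,\qquad K=0 .$$

Restrict $\beta$ to a small compact neighbourhood of $\beta_0$ on which $(t,\beta)\in\mathcal P$ and $|d|<1/2$. We claim that there is $a>0$, independent of $f$ and $\beta$, such that

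$$\int_RW|J|\ge a\int_RW. \tag{5.1}$$

No univalent $H$ satisfies $|d-iyN_H|\equiv1/2$ on $\mathbb H$. Otherwise $1/N_H$ would be holomorphic and $O(y)$, hence identically zero by reflection. By real analyticity, this identity cannot hold on any open set either.

Now tile $R$ by the rectangles $2^{-n}\big([2\pi j,2\pi(j+1)]\times[\frac12,1]\big)$. By rescaling and compactness, the mean of $|J|$ over each rectangle is bounded below. By (2.1), $W$ varies by a bounded factor on each. This proves (5.1).

Take $\eta=a/8$. Since $J\ge-1/4$, we have $|J|\le J+2\eta+\frac12\mathbf 1_{\{J<-\eta\}}$. If $|K|\le a/4$, then (4.1) and (5.1) give

$$\int_{R\cap\{J<-\eta\}}W\ge a\int_RW-C.$$

Choose $\beta<\beta_0$ so close to $\beta_0$ that $|K|\le\min(a/4,\kappa a/2)$. Then (4.2) yields

$$\int_RW\le C+C\int_R|F'|^2\le C(1+\log\|f\|_\infty).$$

For the last inequality, note that $F$ is injective on the cylinder $\mathbb H/2\pi\mathbb Z$ and that $-\log\|f\|_\infty\le\operatorname{Im}F\le C$ on $R$.

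For arbitrary $f\in\mathcal S$ and $r\ge1/2$, apply this to $f(r\zeta)/r$, whose norm is at most $(1-r)^{-2}$. The means $M(y)$ are nonincreasing by subharmonicity. So $\int_RW\ge M(y_0)y_0^\beta/\beta$ with $y_0=\log(1/r)$, and

$$\int_{|\zeta|=r^2}|(\zeta f'/f)^t|\,|d\zeta|\le C(1-r)^{-\beta}\log\frac e{1-r}.$$

Thus $B^*(t)\le\beta<|t|^2/4$. Since $B^*$ is $1$-Lipschitz, it follows that $B^*(t)\le|t|-1$ for $|t|\ge2$.

**Lower bounds.** These come from the standard spirals. Let $\nu=-k\bar t/|t|$ with $0<k<1$. The map $z^{1+\nu}$ of $\mathbb H$ extends by $z\bar z^{\nu}$ to a quasiconformal map of $\mathbb C$ whose Beltrami coefficient is bounded by $k$. So $f=(1-\zeta)^{1+\nu}$ is admissible for $B_k$, and $|(f')^t|\asymp|1-\zeta|^{-k|t|}$. Hence $B_k(t)\ge k|t|-1$. Letting $k\to1$ gives $B_b(t)\ge|t|-1$, which completes the proof of Theorem A. ∎

**Proof of Corollary B.** Since $B^*$ is continuous, it remains to show that

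$$B_k(t)\le\max_{|\tau|=k|t|}B^*(\tau). \tag{5.2}$$

We use holomorphic interpolation, as in [AIPS] and [Pr]. Let $f\in\mathcal S$ have an extension with Beltrami coefficient $\mu$, where $|\mu|\le k$. By the Ahlfors–Bers theorem, the coefficients $\lambda\mu/k$ define a holomorphic family $f_\lambda\in\mathcal S$, $\lambda\in\mathbb D$, with $f_0=\mathrm{id}$ and $f_k=f$.

Fix $r$, and take all integrals over $|\zeta|=r$. Put

$$h_\lambda=\log\frac{\zeta f_\lambda'}{f_\lambda},\qquad Z=\int|e^{th_k}|,\qquad \varphi=\frac{|e^{th_k}|}Z,\qquad \Psi(\lambda)=\int h_\lambda\varphi .$$

Let $Z^*$ be the supremum of $\int|(\zeta g'/g)^\tau|$ over $g\in\mathcal S$ and $|\tau|=k|t|$. For every such $\tau$, Jensen's inequality gives

$$\operatorname{Re}(\tau\Psi(\lambda))\le\log Z^*+\int\varphi\log\varphi .$$

So the right side bounds $k|t||\Psi|$ on $\mathbb D$. Since $\Psi(0)=0$, the Schwarz lemma shows that it also bounds $|t\Psi(k)|$. Therefore

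$$\log Z=\operatorname{Re}(t\Psi(k))-\int\varphi\log\varphi\le\log Z^*.$$

Let $r\to1$. The boundedness of $f$ and the uniform Lipschitz property from Section 2 give (5.2). ∎

## 6. The upper bound in Theorem C

For $H$ univalent in $\mathbb H$ put

$$J_H=y^2|N_H|^2+y\operatorname{Im}N_H .$$

This is the function $J$ for $(t,\beta)=(-2,1)$, where $c=1$, $d=1/2$ and $K=0$.

**Lemma 6.1.** *If $H(i)=0$ and $H'(i)=1$, then for all $\eta,L>0$*

$$\int_{\{|z|<L,\ J_H<-\eta\}}|H'|^{-2}\le C(\eta,L).$$

**Proof.** At $(t,\beta)=(-2,1)$ we have $\min(W,|F'|^2)\le1$. So (4.2) gives

$$\int_{R\cap\{J_F<-\eta/2\}}|F'|^{-2}\le C(\eta). \tag{6.1}$$

By Fatou's lemma this holds for every $f\in\mathcal S$. Take $f(\zeta)=\frac i2H\big(i\frac{1-\zeta}{1+\zeta}\big)$. With $\psi(z)=\tan(z/2)$, its lift satisfies

$$F'=-i\psi'\frac{H'(\psi)}{H(\psi)},\qquad N_F=\psi'N_H(\psi)+\frac{\psi''}{\psi'}-\psi'\frac{H'(\psi)}{H(\psi)} .$$

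Consider the points with $|x|<\pi$, $|\psi|<L$, $\operatorname{Im}\psi<y_0\le1/2$ and $|H'(\psi)|\le1$. There $|H(\psi)|\ge1/8$ by Koebe's theorem. Also $|\psi'|\asymp1$ and $y\psi'=\operatorname{Im}\psi+O(y^2)$. Hence

$$|F'|\le C|H'(\psi)|,\qquad J_F=J_H\circ\psi+O(y),$$

with constants depending only on $L$. For small $y_0=y_0(\eta,L)$, (6.1) therefore bounds the contribution of these points. The parts of the integral where $|H'|>1$, or where the height is at least $y_0$, are uniformly bounded. ∎

Call a holomorphic function $N_0$ on $\mathbb H$ a *model* if either $\operatorname{Im}N_0\ge0$ everywhere, or $N_0=1/(z-x_0)$ with $x_0\in\mathbb R$.

**Lemma 6.2.** *If $J_H\ge0$ on $\mathbb H$, then $N_H$ is a model.*

**Proof.** Assume $N_H\not\equiv0$, and put $\omega=z-1/N_H$. Then $\operatorname{Im}\omega=J_H/(y|N_H|^2)\ge0$, so $\omega$ has no poles. If $\omega$ is a real constant, we are done. Otherwise $\omega$ is a self-map of $\mathbb H$ without fixed points.

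By Wolff's theorem [Sh, Ch. 5], one of two alternatives holds. The first is that $\operatorname{Im}\omega\ge y$ everywhere, which says that $\operatorname{Im}N_H\ge0$. The second is that for some $x_0\in\mathbb R$,

$$\frac{\omega(x_0+iy)-x_0}{iy}\to a\in(0,1]\qquad(y\to0).$$

Then $1/(iyN_H(x_0+iy))\to1-a\in[0,1)$, which contradicts (2.1). ∎

For a dyadic interval $I$ with centre $x_I$, put $z_I=x_I+i|I|$ and define its *mass*

$$m(I)=|I|^2\,|H'(z_I)|^{-2}.$$

Call $I$ *good* if some model $N_0$ satisfies $|N_H-N_0|<10^{-6}/|I|$ on the rectangle

$$Q_I=\{|x-x_I|\le1000|I|,\ |I|/2\le y\le|I|\}.$$

Otherwise call $I$ *bad*. All constants in the rest of this section are absolute.

**Lemma 6.3.** *For every $I$,* $\ \sum_{I'\subset I,\ I'\text{ bad}}m(I')\le C_1m(I)$.

**Proof.** The normalized maps for which $[0,1]$ is bad form a compact family. By Lemma 6.2, each of them has $J_H<0$ somewhere. By compactness and rescaling, there are absolute $\eta,L>0$ such that every bad $I'$ has the following property: the part of $\{J_H<-\eta\}$ within hyperbolic distance $L$ of $z_{I'}$ has area at least $\eta|I'|^2$.

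The integral of $|H'|^{-2}$ over this set is at least a constant times $m(I')$. These sets have bounded overlap. Rescale $I$ to $[0,1]$, normalize $H$, and apply Lemma 6.1. ∎

**Lemma 6.4.** *Let $\mathcal G_n(I)$ be the set of $n$-th generation descendants $I'$ of $I$ such that all dyadic intervals strictly between $I'$ and $I$ are good. Then*

$$\sum_{I'\in\mathcal G_n(I)}m(I')^{3/4}\le C_2\,m(I)^{3/4},\qquad\text{and hence}\qquad\sum_{I'\in\mathcal G_n(I)}m(I')\le C_2^{4/3}m(I).$$

**Proof.** Put $\tau=y\,\partial_y\log|H'|=-y\operatorname{Im}N_H$. By (2.1), $\tau\le1$. Integrating along the vertical line through $z_{I'}$ gives

$$m(I')\le Cm(I)\qquad\text{for all }I'\subset I. \tag{6.2}$$

Call $I'\subset I$ *admissible* if all its strict ancestors contained in $I$ are good. By passing to the two children of $I$, it suffices to bound the sum over admissible intervals of generation $n$. Call $I'$ a *tip* if $\tau(z_{I'})>10^{-4}$. For the model $N_0=1/(z-x_0)$, note that $-y\operatorname{Im}N_0=y^2/|z-x_0|^2$.

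(i) *If $I'$ is good and not a tip, then $\tau\le1/100$ on $I'\times[|I'|/2,|I'|]$, and the children of $I'$ are not tips.*

Indeed, if its model is $1/(z-x_0)$, then $|z_{I'}-x_0|\ge99|I'|$. So for either type of model, $\tau\le y^2/(98|I'|)^2+10^{-6}$ on that box. This gives both assertions.

(ii) *Two admissible tips $I_1,I_2$ of the same generation satisfy $|x_{I_1}-x_{I_2}|\le202|I_1|$.*

We use induction on the generation. The parents of $I_1$ and $I_2$ are good and admissible, and they are tips by (i). By the inductive hypothesis, both $z_{I_1}$ and $z_{I_2}$ lie in $Q_{\hat I}$, where $\hat I$ is the parent of $I_1$. The model of $\hat I$ satisfies $-y\operatorname{Im}N_0>10^{-4}-10^{-6}$ at both points. It is therefore $1/(z-x_0)$, with $|z_{I_j}-x_0|\le101|I_j|$ for $j=1,2$. This proves (ii).

So each generation contains at most $203$ admissible tips. For an admissible $I'$ of generation $n$, let $I''$ be the smallest tip with $I'\subset I''\subset I$, or let $I''=I$ if there is none. Suppose $I''$ lies $k$ generations above $I'$. By (i), vertical integration and (6.2),

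$$m(I')\le C2^{-1.98k}m(I'')\le C2^{-1.98k}m(I).$$

Each $k$ occurs for at most $204\cdot2^k$ intervals $I'$. Since $\frac34\cdot1.98>1$, the sum over $k$ converges. ∎

**Proof of the upper bound.** Let $H=F$ be the lift of any $f\in\mathcal S$. Let $I_0$ be a dyadic interval of length $1$, so that $m(I_0)\asymp1$. Ancestors are counted only inside $I_0$.

Let $s_j$ be the total mass of the bad intervals in $I_0$ that have exactly $j$ bad strict ancestors. Lemma 6.3 gives $\sum_{i\ge0}s_i\le C$ and $\sum_{i\ge j}s_i\le C_1s_j$. So the tails decay geometrically, and $s_j\le C\sigma^j$ for an absolute $\sigma\in(0,1)$.

Let $\mathcal D_{n,j}$ be the set of $n$-th generation descendants of $I_0$ with exactly $j$ bad strict ancestors. Then

$$\sum_{\mathcal D_{n,j}}m\le C\sigma^j,\qquad \sum_{\mathcal D_{n,j}}m^{3/4}\le C\binom njC_2^{\,j}.$$

For the first bound, group the intervals by their smallest bad strict ancestor (use $I_0$ if $j=0$) and apply Lemma 6.4. For the second, fix the generations of the bad ancestors and apply Lemma 6.4 a total of $j+1$ times.

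Let $0<\varepsilon\le1/4$ and $b=C_2\sigma^{1/(4\varepsilon)}$. We have $1-\frac\varepsilon2=(1-2\varepsilon)+2\varepsilon\cdot\frac34$ and $\binom nj\le b^{-j}e^{bn}$. Hölder's inequality gives

$$\sum_{\mathcal D_{n,j}}m^{1-\varepsilon/2}\le Ce^{2\varepsilon bn}\big[\sigma^{1-2\varepsilon}(C_2/b)^{2\varepsilon}\big]^j\le Ce^{2\varepsilon bn}.$$

Sum over $0\le j\le n$, and cover $[0,2\pi]$ by seven unit intervals. By Koebe distortion,

$$\int_0^{2\pi}|F'(x+i2^{-n})|^{-2+\varepsilon}dx\le C(n+1)\,2^{n(1-\varepsilon)}e^{2\varepsilon bn}.$$

Hence $B^*(-2+\varepsilon)\le1-\varepsilon+3\varepsilon C_2\sigma^{1/(4\varepsilon)}$. This is the upper bound in Theorem C. ∎

## 7. The lower bounds near $\pm2$

We use the elementary fact that if $\int_{\mathbb D}|f'|^t(1-|\zeta|)^{\beta-1}=\infty$, then $\beta_f(t)\ge\beta$.

### 7.1. Near $t=-2$

The example is a quantitative version of the branching slit construction of Carleson and Makarov [CM].

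Let $\mathcal K$ consist of the univalent maps $\Phi$ of $\mathbb C\setminus[-2,2]$ with

$$\Phi(\bar z)=\overline{\Phi(z)},\qquad \Phi(z)=z+b+O(1/z),\quad|b|\le1 .$$

These maps send $\mathbb H$ into $\mathbb H$. The omitted set lies within distance $2$ of $b$, so $|\Phi(z)-z|\le5$ by the maximum principle. Consequently $\Phi'=1+O(|z|^{-2})$ uniformly for $|z|\ge3$. By Montel's and Hurwitz's theorems, $\mathcal K$ is complete in the metric $\sup_{|z|\ge3}|\Phi-\tilde\Phi|$.

For small $h>0$ put $r=h/20$, and define

$$s(z)=1+\sqrt{(z-1)^2-h^2},\qquad\Phi_a(z)=a+r\,\Phi\Big(\frac{z-a}r\Big)\quad(a=0,1),$$

$$g=s\circ\Phi_1-s(\Phi_1(0)),\qquad \mathcal T\Phi=g\circ\Phi_0 .$$

The branch is chosen with $s(z)\sim z$ at infinity, so that $s$ maps $\mathbb H$ onto $\mathbb H\setminus(1,1+ih]$.

Each factor of $\mathcal T\Phi$ is symmetric, is univalent off a real interval of length $O(h)$ about $0$ or $1$, and moves points by $O(h)$. Hence $\mathcal T$ maps $\mathcal K$ into itself. For $|z|\ge3$, the map $\Phi$ enters $\mathcal T\Phi(z)$ only through values at points of modulus at least $3$, each multiplied by $r$. All the factors have bounded derivatives at the points involved. So $\mathcal T$ has Lipschitz constant $O(h)$, and it has a fixed point $\Phi$.

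The map $H=\Phi^2/2=(g\circ\Phi_0)^2/2$ is univalent in $\mathbb H$. Put $q=2-\varepsilon$, $\delta=h^3$ and $\beta=1-\varepsilon+\delta$. With $D=\{z\in\mathbb H:|z|<2\}$, let

$$Z=\int_D|H'|^{-q}y^{\beta-1}\in(0,\infty].$$

We find two disjoint copies of $D$ inside $D$. Let $u\in D$, so that $|\Phi(u)|\le7$.

*First copy: $z=ru$.* We have $g(0)=0$, and $g'=1+O(h^2)$ on $|z|\le1/2$. Hence

$$H'(ru)=g(r\Phi(u))\,g'(r\Phi(u))\,\Phi'(u)=(1+O(h^2))\,rH'(u).$$

This copy contributes at least $(1-Ch^2)r^\delta Z$.

*Second copy: $z=\Phi_0^{-1}(1+ru)$.* Near $1$ the map $\Phi_0$ is symmetric and $\Phi_0'=1+O(h^2)$. So $y\asymp r\operatorname{Im}u$ and $dA(z)\asymp r^2dA(u)$. Also $|s'(1+\omega)|\le2|\omega|/h$ for $|\omega|\le7r$. Hence

$$|H'(z)|\le C|s'(1+r\Phi(u))\,\Phi'(u)|\le C|H'(u)|.$$

This copy contributes at least $c_1h^qr^\delta Z$, where $c_1>0$ is absolute.

Therefore $Z\ge r^\delta(1-Ch^2+c_1h^{2-\varepsilon})Z$. Take $h=e^{-C_3/\varepsilon}$, where $C_3\ge1$ satisfies $c_1e^{C_3}\ge C+1$. For small $\varepsilon$ the factor is at least $r^{\delta}(1+h^2)>1$. This forces $Z=\infty$.

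Let $\psi$ map $\mathbb D$ conformally onto $\{z\in\mathbb H:|z|<3\}$. Then $f=H\circ\psi$ is bounded and univalent. On $\psi^{-1}(D)$ we have $|\psi'|\asymp1$ and $\operatorname{Im}\psi\asymp1-|\zeta|$. Thus

$$B_b(-2+\varepsilon)\ge\beta=1-\varepsilon+e^{-3C_3/\varepsilon}.$$

### 7.2. Near $t=2$

The last assertion of Theorem C needs the known bound

$$B_b(2-\varepsilon)\ge1-\varepsilon+c_2\varepsilon^2 \tag{7.1}$$

from [JM]. We include a short example for completeness.

Put $t=2-\varepsilon$, $\eta=\varepsilon/20$ and $\varrho=\frac12-\eta$. Then $4\varrho^t\ge e^{\varepsilon/4}$. In $[0,1]^2$ take four squares of side $\varrho$, concentric with its four quarters. Form a tree from the following segments:

* the vertical segment $\{\frac12\}\times[0,\frac12+\frac\eta4]$;
* the horizontal segments over $[\frac14,\frac34]$ at heights $\frac\eta4$ and $\frac12+\frac\eta4$;
* the four upward segments of length $\frac\eta4$ from the endpoints of the horizontal ones.

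This tree joins the bottom midpoint of the unit square to the bottom midpoints of the four small squares, and otherwise avoids them. Repeat the construction in each small square, indefinitely. Thicken every segment of generation $n$ to an open rectangle by adding a margin $\eta\varrho^n/100$. The union is a bounded simply connected domain $\Omega$. Let $f:\mathbb D\to\Omega$ be conformal, with $f(0)$ the root of the tree.

Consider the $4^n$ disjoint disks of radius $\eta\varrho^n/200$ about the roots of generation $n$. Following the tree shows that they lie within hyperbolic distance $Cn/\varepsilon$ of $f(0)$. So on these disks $1-|f^{-1}|\ge e^{-Cn/\varepsilon}$, while $\operatorname{dist}(\cdot,\partial\Omega)\le\varrho^n$. For $\beta=t-1+\delta$ with $\delta>0$, Koebe's theorem gives

$$\int_{\mathbb D}|f'|^t(1-|\zeta|)^{\beta-1}\asymp\int_\Omega\operatorname{dist}(\cdot,\partial\Omega)^{t-2}(1-|f^{-1}|)^\delta\ge c(\varepsilon)\big(4\varrho^te^{-C\delta/\varepsilon}\big)^n$$

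for every $n\ge1$. If $\delta=c_2\varepsilon^2$ with $c_2$ small, the right side is unbounded. This proves (7.1).

For small $\varepsilon$ we conclude that

$$B_b(-2+\varepsilon)\le1-\varepsilon+e^{-c_0/\varepsilon}<1-\varepsilon+c_2\varepsilon^2\le B_b(2-\varepsilon).$$

This completes the proof of Theorem C. ∎
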